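\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\real}{\mathbb R}
\newcommand{\rat}{\mathbb Q}
\newcommand{\nat}{\mathbb N}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\ma}{\mathsf{Max}}
\newcommand{\mi}{\mathsf{Min}}
\newcommand{\Ach}{\mathsf{Ach}}
\newcommand{\Reach}{\mathsf{Reach}}
\newcommand{\MeanInf}{\mathsf{MeanInf}}
\newcommand{\rwd}{\mathsf{rwd}}
\newcommand{\lab}{\mathsf{lab}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\enc}{\mathsf{enc}}
\newcommand{\Code}{\mathsf{Code}}
\newcommand{\ins}[1]{\mathsf{#1}}
\newcommand{\step}[1]{\par\smallskip\noindent{\em #1}}
\newcommand{\defn}[1]{\par\smallskip\noindent{\bf #1}}

\begin{document}
\sloppy

\title{\bf Perfect-Information Stochastic Games\\ with Multiple Objectives Realize\\ All Effectively Analytic Convex Sets}
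\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Perfect-information stochastic games model a controller that faces both an
adversary and chance. When the controller has several objectives, each with
its own probability threshold, the central object is the achievable set: the
threshold vectors that a single randomized strategy can guarantee.
The shape of this set and the decidability of membership have been open even
for reachability objectives.
We determine exactly which sets are its rational sections.
A set of probability vectors is such a section if and only if it is convex and
effectively analytic~($\Sigma^1_1$). For stopping games the condition is that it
be convex and effectively closed.
Each of these sets occurs as a face of an achievable set, using four auxiliary
targets, and the first characterization also holds for games without
probabilistic states.
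In particular, the achievable set of a finite game need not be Borel.
The construction shows that achievability is $\Sigma^1_1$-complete, already in
one fixed game with four targets, and that the constrained optimal values of
stopping games are exactly the upper semicomputable numbers in $[0,1]$.
For mean-payoff objectives, the case left open by Chatterjee and Doyen,
achievability is both $\Sigma^1_1$-hard and $\Pi^1_1$-hard.
\end{abstract}

\section{Introduction}\label{sec:intro}

A controller for a stochastic system usually has to meet several requirements,
each with its own level of confidence. For instance, it may have to keep the
average power consumption low with probability $0.9$, and the average latency
low with probability $0.99$. Such requirements compete, and a designer wants to
know which combinations can be guaranteed against a hostile environment.
This paper describes the trade-offs that can arise in a finite model.

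\step{Perfect-information stochastic games.}
The model is a finite graph on which a token is moved by player~$\ma$ (the
controller), by player~$\mi$ (the environment), or by chance, depending on the
current state~\cite{Con92}. Without player~$\mi$ it is a Markov decision process
(MDP). A game is \emph{stopping} if it ends in an absorbing state with
probability~$1$, however the players behave.

\step{Multiple probability thresholds.}
Given objectives $\Omega_1,\dots,\Omega_k$, a vector $p$ is \emph{achievable} if
one strategy of player~$\ma$ satisfies each $\Omega_j$ with probability at least
$p_j$ against every strategy of player~$\mi$. Strategies may use memory and
randomization. The achievable vectors form a convex set, whose maximal elements
are the optimal trade-offs.

\step{Computational questions.}
Chatterjee and Doyen~\cite{CD16} showed that it is coNP-complete to decide whether
a conjunction of mean-payoff-inf objectives can be ensured with a given
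probability. They left open the problem with one threshold for each objective,
and noted that it is open for reachability objectives too. Behind this decision
problem lies a geometric one: what can an achievable set look like?
Brenguier and Forejt~\cite{BF16} proposed a description of its shape as a
route to algorithms.

\step{Previous results.}
The following was known.
\begin{enumerate}
\item {\em MDPs.} For reachability objectives the achievable set is a computable
polytope~\cite{EKVY08}. Multiple thresholds on mean-payoff objectives are
decidable as well~\cite{RRS17}.
\item {\em Two objectives.} In stopping games with two total-reward objectives the
achievable set is a polyhedron, and achievability is decidable~\cite{BF16}.
\item {\em Any number of objectives.} For total-reward objectives the problem is
PSPACE-hard, and it is undecidable if player~$\ma$ may not
randomize~\cite{CFKSW13}. For reachability objectives the achievable set can be
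approximated to any precision~\cite{ACKWW20}. The latter paper records that the
set was not known to be closed, nor to be spanned by finitely many points.
Decidability for randomized strategies is stated as open
in~\cite{CD16,ACKWW20,GLM26}.
\end{enumerate}

\step{Our contributions.}
Let $\Delta_d$ be the simplex of probability vectors in $\real^d$. Every bounded
convex set can be placed in some $\Delta_d$ by a rational affine embedding, so we
state our results for sets $K\subseteq\Delta_d$. The first three items concern
reachability objectives.
\begin{enumerate}
\item {\em General games.} A set $K$ is a rational section of an achievable set if
and only if it is convex and $\Sigma^1_1$. For each such $K$ there is a game with
$d+4$ targets in which
\[
\bigl\{\tfrac18(1,1,1,x_1,\dots,x_d,4)\mid x\in K\bigr\}
\]
is a face of the achievable set. Games without probabilistic states have the same
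sections (Theorem~\ref{thm:general}).
\item {\em Stopping games.} The sections are exactly the convex effectively closed
sets (Theorem~\ref{thm:stopping}). The numbers obtained by maximizing one
probability subject to thresholds on others are exactly the upper semicomputable
numbers in $[0,1]$ (Corollary~\ref{cor:values}).
\item {\em Complexity.} Achievability is $\Sigma^1_1$-complete. It is
$\Pi^0_1$-complete in stopping games, and $\Sigma^0_1$-complete under
finite-memory strategies. Each lower bound holds in a fixed game with four targets
(Theorem~\ref{thm:complexity}).
\item {\em Mean-payoff objectives.} The problem of~\cite{CD16} is $\Sigma^1_1$-hard
and $\Pi^1_1$-hard. Hence it has no many-one reduction to its reachability version
(Theorem~\ref{thm:meanpayoff}).
\end{enumerate}
Convexity and $\Sigma^1_1$-definability follow almost directly from the definition
of achievability. Thus the finiteness of the game puts no further restriction on
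the sections. An achievable set may have a disc as a face, may fail to be closed,
and may fail to be Borel (Corollary~\ref{cor:shapes}).

\step{Key technical insights.}
The proofs rest on three ideas.
\begin{itemize}
\item If the thresholds of disjoint targets sum to~$1$, player~$\ma$ must deliver
an exact amount of probability to each target. The amounts still to be delivered
behave as real registers. With one more register holding their sum, player~$\mi$
can enforce exact multiplication by constants (Section~\ref{sec:programs}).
\item Randomization lets player~$\ma$ split the register vector. Three registers
store counters as a point of a parabola, and no split can change that point.
The other registers carry a real vector $x$, which can be tested against
half-spaces computed by the counters (Section~\ref{sec:machines}).
\item All probability must eventually be delivered, so a loop that leaves a nonzero
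register untouched must be exited. This implements the choice of an arbitrary
natural number, which produces non-closed sets. Random choices turn $x$ into a
martingale, and convexity makes this harmless (Section~\ref{sec:general}).
\end{itemize}

\step{Related works.}
The idea of storing counters at extreme points of a convex set, so that averaging
cannot alter them, is taken from the work of Chodil and Ku\v{c}era on PCTL
satisfiability~\cite{CK24,CK25}. Coding counters by prime powers goes back to
Minsky~\cite{Min67}. Synthesis for PCTL is highly undecidable already in
MDPs~\cite{BBFK06}, but there probability constraints may be nested, whereas here
they are imposed only at the initial state. Games in which a prescribed
expectation must be met exactly were studied in~\cite{CFKSTU12}. Our flows combine
the set-valued equations of~\cite{CFKSW13} with the realization weights of the
sequence form~\cite{KMS96}. Boolean combinations of mean-payoff conditions on a
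single play give a different undecidable problem~\cite{Vel15}.
Corollary~\ref{cor:values} is in the spirit of the Hochman--Meyerovitch
characterization of the entropies of multidimensional shifts of finite
type~\cite{HM10}.

\section{Definitions}\label{sec:def}

\defn{Vectors.}
Vectors are compared componentwise, and $e_j$ is the $j$-th unit vector. For
$y\in\real_+^k$ let $|y|=\sum_j y_j$, and let
$\Delta_k=\{y\in\real_+^k\mid |y|=1\}$. We write $\lambda\circ y$ for the
componentwise product.

\defn{Perfect-information stochastic games.}
A \emph{game} $\GG$ is a finite directed graph in which every state has a
successor. Its set $S$ of states is partitioned into $\ma$~states, $\mi$~states
and probabilistic states. The edges leaving a probabilistic state $s$ carry
positive rational probabilities $\delta(s,s')$ with sum~$1$. The game is
\emph{deterministic} if it has no probabilistic state. A \emph{sink} is a state
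whose only successor is itself.

\defn{Plays and strategies.}
A \emph{play} is an infinite path and a \emph{history} is a finite one.
A \emph{strategy} of a player maps each history ending in a state of that player to
a distribution on the successors. It is \emph{pure} if these distributions are
point masses. It has \emph{finite memory} if they depend only on the state of a
deterministic finite automaton that reads the history. Strategies $\sigma$ of
$\ma$ and $\pi$ of $\mi$, with an initial state $s$, define a probability measure
$\mathbb P_s^{\sigma,\pi}$ on plays. A game is \emph{stopping} if a sink is
reached with probability~$1$ for all $s,\sigma,\pi$.

The \emph{weight} $w_\sigma(\rho)$ of a history $\rho$ is the product of the
probabilities that $\sigma$ and $\delta$ give to its moves, where moves of $\mi$
count as~$1$. It is the probability of $\rho$ under any pure $\pi$ consistent
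with~$\rho$. Every strategy of $\mi$ is equivalent to a mixture of pure ones, so
the guarantees of $\sigma$ need only be checked against pure strategies.

\defn{Objectives.}
For a \emph{target} $T\subseteq S$, the objective $\Reach(T)$ is the set of plays
that visit~$T$. For a reward function $\rwd_j:S\to\rat$, the objective
$\MeanInf_j$ is the set of plays $s_0s_1\dots$ with
$\liminf_{\ell}\frac1\ell\sum_{i<\ell}\rwd_j(s_i)\ge0$.

\defn{Achievable sets and sections.}
Fix objectives $\Omega_1,\dots,\Omega_k$ and an initial state~$s$. A strategy
$\sigma$ \emph{achieves} $p\in[0,1]^k$ if
$\mathbb P_s^{\sigma,\pi}(\Omega_j)\ge p_j$ for all $\pi$ and~$j$. The
\emph{achievable set} $\Ach$ consists of the vectors achieved by some strategy.
The \emph{achievability problem} asks whether a given rational vector lies in the
achievable set of a given game. A set $K\subseteq\Delta_d$ is a \emph{(rational)
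section} of $\Ach$ if $K=\{x\in\Delta_d\mid\psi(x)\in\Ach\}$ for an injective
affine map $\psi$ with rational coefficients.

\defn{Effective sets.}
A \emph{box} is a possibly empty product of open intervals with rational
endpoints. A set $K\subseteq\real^d$ is \emph{effectively closed} if its
complement is the union of a computable sequence of boxes. It is \emph{effectively
analytic}, or $\Sigma^1_1$, if there is a computable sequence of boxes $B_i$ and
words $v_i\in\nat^*$ such that
\begin{equation}\label{eq:analytic}
x\in K\iff\exists f\in\nat^\omega\ \forall i:\
\text{if $v_i$ is a prefix of $f$, then }x\notin B_i.
\end{equation}
A real $\xi$ is \emph{upper semicomputable} if the set of rationals above $\xi$ is
computably enumerable. Hardness refers to computable many-one reductions.

We use the following standard facts~\cite{Mos09}. A set defined by existential
quantifiers over reals or sequences of reals, followed by an arithmetical
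condition, is~$\Sigma^1_1$. Some $\Sigma^1_1$ subset of $[0,1]$ is not Borel. There
is a uniformly computable sequence of nonempty trees
$\mathcal T_e\subseteq\nat^*$ such that
$\{e\mid\mathcal T_e\text{ has an infinite branch}\}$ is $\Sigma^1_1$-complete,
and this set is not~$\Pi^1_1$. We also use the decidability of the first-order
theory of the reals~\cite{Tar51}.

\defn{Barycenter lemma.}
In finite dimension the next fact needs no closedness assumption.

\begin{lemma}[cf.~\cite{RW58}]\label{lem:bary}
If a bounded random vector $X$ lies almost surely in a convex set
$K\subseteq\real^d$, then $\mathbb E X\in K$.
\end{lemma}

\begin{proof}
Use induction on the dimension of $K$; dimension~$0$ is trivial. If
$\mathbb EX\notin K$, some affine function $g$ is nonnegative and nonconstant on
$K$ and has $g(\mathbb EX)\le0$. Then $g(X)=0$ almost surely. The induction
hypothesis for $K\cap\{g=0\}$ gives $\mathbb EX\in K$, a contradiction.
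\end{proof}

\section{Exact Register Operations under Randomized Strategies}\label{sec:programs}

We show that games can execute a small programming language over real registers.

\step{Key ideas.}
We first describe strategies by vector-valued flows, which obey linear rules. We
then build gadgets that force a flow to follow a program. For convenience sinks
pay vectors at first, and we return to reachability objectives at the end.

\subsection{Strategies as flows}

In a \emph{labelled game} of dimension $k$, each sink $z$ has a rational label
$\lab(z)\in\Delta_k$. The \emph{outcome} from $s$ is
$\out(\sigma,\pi)=\sum_z\mathbb P_s^{\sigma,\pi}(\Reach(\{z\}))\,\lab(z)$.
A vector $p\in\Delta_k$ is \emph{enforceable} if some $\sigma$ has
$\out(\sigma,\pi)=p$ for all~$\pi$. Since $|\out(\sigma,\pi)|\le1$, it is
equivalent to ask that $\out(\sigma,\pi)\ge p$ for all~$\pi$. The game is
\emph{abortable} if from every state player~$\mi$ can force a sink within a
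bounded number of moves.

In this section histories end at the first sink. A \emph{flow} from $s$ gives each
history $\rho$ from $s$ a vector $m(\rho)\in\real_+^k$. It obeys the following
rules, where $s'$ ranges over the successors of the last state of~$\rho$:
\begin{itemize}
\item if $\rho$ ends in a sink $z$, then $m(\rho)=|m(\rho)|\,\lab(z)$, and no other
rule applies;
\item if $\rho$ ends in a $\mi$ state, then $m(\rho s')=m(\rho)$ for all $s'$;
\item if $\rho$ ends in a $\ma$ state, then $m(\rho)=\sum_{s'}m(\rho s')$;
\item if $\rho$ ends in a probabilistic state $\hat s$, then
$m(\rho)=\sum_{s'}m(\rho s')$ and $|m(\rho s')|=\delta(\hat s,s')\,|m(\rho)|$.
\end{itemize}
The \emph{value} of the flow is $m(s)$. The flow is \emph{vanishing} if, for every
pure $\pi$, the sum of $|m(\rho)|$ over the histories with $\ell$ moves that are
consistent with $\pi$ tends to $0$ as $\ell\to\infty$.

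\begin{lemma}\label{lem:flow}
Consider an abortable labelled game and a vector $p\in\Delta_k$.
\begin{enumerate}
\item[(a)] For every flow $m$ of value $p$ there is a strategy $\sigma$ with
$w_\sigma=|m|$, and it satisfies $\out(\sigma,\pi)\le p$ for all~$\pi$.
\item[(b)] If $\out(\sigma,\pi)\le p$ for all $\pi$, then $w_\sigma=|m|$ for some
flow $m$ of value~$p$.
\item[(c)] The vector $p$ is enforceable if and only if it is the value of a
vanishing flow.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em From flows to strategies.}
Put $\sigma(\rho)(s')=|m(\rho s')|/|m(\rho)|$ whenever $m(\rho)\ne0$. Then
$w_\sigma=|m|$ by induction. Now let $\sigma$ be any strategy with
$w_\sigma=|m|$, and let $\pi$ be pure. By the rules, $p$ is the sum of $m(\rho)$
over the histories consistent with $\pi$ that have $\ell$ moves or end earlier in
a sink. A history ending in a sink $z$ contributes its probability times
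$\lab(z)$. Letting $\ell\to\infty$ gives $\out(\sigma,\pi)\le p$, which proves~(a).
Equality holds exactly when a sink is reached almost surely. So it holds for all
$\pi$ exactly when $m$ is vanishing.

\step{From strategies to flows.}
Let $m_j(\rho)$ be $w_\sigma(\rho)$ times the supremum, over the strategies of
$\mi$, of the $j$-th coordinate of the outcome when $\sigma$ continues from~$\rho$.
The rule for sinks holds. At $\ma$ states and probabilistic states,
$m(\rho)=\sum_{s'}m(\rho s')$. At $\mi$ states, $m(\rho s')\le m(\rho)$.
Since $\mi$ can force a sink, $|m(\rho)|\ge w_\sigma(\rho)$ for all~$\rho$.

We show by induction that $|m(\rho)|=w_\sigma(\rho)$. Initially $m(s)\le p$ and
$|m(s)|\ge1$, so $m(s)=p$. At a $\ma$ state or a probabilistic state,
$\sum_{s'}|m(\rho s')|=w_\sigma(\rho)=\sum_{s'}w_\sigma(\rho s')$, which forces
equality term by term. At a $\mi$ state, $m(\rho s')\le m(\rho)$ and
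$|m(\rho s')|\ge w_\sigma(\rho s')=|m(\rho)|$, so $m(\rho s')=m(\rho)$. Hence $m$
is a flow, which proves~(b). Part~(c) follows from (a), (b) and the case of
equality above.
\end{proof}

\subsection{Scaling programs}

A \emph{scaling program} with $n$ registers is a finite set of locations, each with
one instruction that names its (distinct) successor locations. A \emph{run} from
$(q,y)$ labels the tree of paths from location $q$ by vectors of $\real_+^n$, with
$y$ at the root. The instructions impose the following conditions on a node with
label~$y'$:
\begin{itemize}
\item $\ins{accept}(C)$, for a nonzero rational polyhedral cone
$C\subseteq\real^n_+$: the node is a leaf and $y'\in C$;
\item $\ins{all}(q_1,\dots,q_l)$: every child has label $y'$;
\item $\ins{split}(q_1,\dots,q_l)$: the labels of the children sum to $y'$;
\item $\ins{scale}(\lambda);q'$, for a rational $\lambda\in(0,1]^n$: the only child
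has label $\lambda\circ y'$.
\end{itemize}
A \emph{resolution} is a subtree that contains the root, one child of each of its
$\ins{all}$ nodes, and all children of its other nodes. A run is \emph{vanishing}
if, in every resolution, the sum of $|y'|$ over the labels $y'$ at depth $\ell$
tends to~$0$. The zero labelling is always a run. Positive multiples and subtrees
of runs are runs, and these operations preserve vanishing. A $\ins{scale}$
instruction is \emph{halving} if $\lambda_i\le\frac12$ for all~$i$. A program is
\emph{contracting} if each of its cycles contains a halving instruction.

\begin{lemma}\label{lem:compile}
From a scaling program $\PP$ with $n$ registers one can construct a deterministic
abortable labelled game $\GG_\PP$ of dimension $n+1$, with a state $[q]$ for each
location $q$, such that the following holds.
\begin{enumerate}
\item[(a)] A flow from $[q]$ has the form $(y,|y|)$ on every history that ends in a
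state $[q']$. These vectors $y$ form a run from $q$, and every run arises in this
way.
\item[(b)] The flow is vanishing if and only if the run is.
\end{enumerate}
If $\PP$ is contracting, one can also construct a stopping abortable labelled game
with properties (a) and~(b).
\end{lemma}

\begin{proof}
Write the vectors of $\real_+^{n+1}$ as $(y,c)$.

\step{Basic states.}
Let $C\subseteq\real^{n+1}_+$ be a nonzero rational polyhedral cone. The state
$\ins{check}(C)$ belongs to $\ma$, and its successors are sinks labelled by the
vertices of $C\cap\Delta_{n+1}$. The values of the flows from it are exactly the
vectors of~$C$.

The state $\ins{guard}(C)$ belongs to $\mi$, and has one edge to $\ins{check}(C)$
and one edge onward. A flow vector passes it unchanged and must lie in~$C$.

The state $\ins{drop}(i)$ belongs to $\ma$, and has one edge to a sink labelled
$e_i$ and one edge onward. It lets coordinate $i$ decrease to any nonnegative
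value, and preserves the other coordinates.

\step{Gadgets.}
The gadget of location $q$ begins with $[q]=\ins{guard}(c=|y|)$. For
$\ins{accept}(C)$ it continues to $\ins{check}(\{(y,|y|)\mid y\in C\})$. For
$\ins{all}$ it continues to a $\mi$ state, and for $\ins{split}$ to a $\ma$ state,
with successors $[q_1],\dots,[q_l]$. For $\ins{scale}(\lambda);q'$ it continues
along the chain
\[
\ins{drop}(1),\ \ins{guard}(C_1),\ \dots,\ \ins{drop}(n),\ \ins{guard}(C_n),\
\ins{drop}(n+1),\ [q'],
\]
where $C_i$ is defined by $c=\sum_{j\le i}y_j/\lambda_j+\sum_{j>i}y_j$. The game is
abortable because $\mi$ can leave at the next guard.

\step{Proof of (a).}
The histories that end in a state $[q']$ correspond bijectively to the paths of
the program. Only the $\ins{scale}$ gadget needs an argument. Suppose it is entered
with $(y,|y|)$. By induction on $i$, the only vector that can pass
$\ins{guard}(C_i)$ is
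$(\lambda_1y_1,\dots,\lambda_iy_i,y_{i+1},\dots,y_n,|y|)$. The guard $[q']$ then
forces the vector $(\lambda\circ y,|\lambda\circ y|)$. These decreases are all
possible, since $\lambda_i\le1$.

\step{Proof of (b).}
Fix a pure $\pi$. The total of $|m|$ on consistent histories does not increase when
histories are replaced by their extensions, and each gadget is acyclic. So the
total after $\ell$ moves has the same limit as the total on entering a gadget at
depth~$\ell$. A strategy $\pi$ that moves onward at all guards defines a
resolution, and every resolution arises in this way. For such $\pi$, the second
total is twice the total of the labels at depth $\ell$ of the resolution. Leaving
at some guards only removes terms from this total. This proves~(b).

\step{Stopping games.}
In the gadget of each halving instruction, insert a probabilistic state just before
$\ins{drop}(n+1)$. It moves to a sink labelled $e_{n+1}$ with probability
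$\frac13$, and onward otherwise. The vector at that point is $(\lambda\circ y,|y|)$,
whose sum is at most $\frac32|y|$. So the new state lowers $c$ by at most
$\frac12|y|$, leaving $c\ge\frac12|y|\ge|\lambda\circ y|$. The gadget can still be
completed, with the same result, and (a) and (b) are proved as before. If $\PP$ is
contracting, every cycle outside the sinks meets one of the new states, so the game
is stopping.
\end{proof}

\step{Illustration.}
Take $n=1$ and $\lambda=\frac12$. The flow along the chain is
$(\frac12,\frac12)\to(\frac14,\frac12)\to(\frac14,\frac14)$. At $\ins{drop}(1)$,
player~$\ma$ must move to the sink with probability exactly~$\frac14$. Otherwise
$\mi$ ends the game at the next guard in a sink labelled $(\frac13,\frac23)$, and
the outcome differs from $(\frac12,\frac12)$.

\subsection{From labels to targets}

\begin{lemma}\label{lem:targets}
Let $\GG$ be a labelled game of dimension $k$.
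\begin{enumerate}
\item[(a)] One can construct a game with $k$ sinks $\top_1,\dots,\top_k$ in which
the probabilities of reaching these sinks are the coordinates of the outcome
in~$\GG$. With the sinks as targets, $\Ach\cap\Delta_k$ is the set of enforceable
vectors of $\GG$. The new game is stopping if $\GG$ is.
\item[(b)] If $\GG$ is deterministic and abortable, one can construct a
deterministic game with reachability objectives, and a rational vector $u$, such
that $p\in\Delta_k$ is enforceable in $\GG$ if and only if $(p,u,u)$ is achievable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), turn each sink $z$ into a probabilistic state that moves to $\top_j$ with
probability $\lab(z)_j$.

For (b), let $D\ge2$ be a common denominator of the labels, and let $u\in\Delta_D$
be uniform. For a sink $z$, write
$\lab(z)=\frac1D\sum_{j\in\mathbb Z/D}e_{i_j}$. Turn $z$ into a $\mi$ state whose
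successors are two $\ma$ states $z_0,z_1$. At $z_\beta$, player~$\ma$ picks
$j\in\mathbb Z/D$ and moves to a new sink. There are $k+2D$ targets, and this sink
belongs to the three targets indicated by $(e_{i_j},e_j,e_{j+\beta})$. Label it
with one third of this vector. Then $(p,u,u)$ is achievable if and only if
$\frac13(p,u,u)$ is enforceable.

A vector is the value of a flow from $z$ if and only if it has both forms
\[
\sum_j\mu_j(e_{i_j},e_j,e_j)=\sum_j\mu'_j(e_{i_j},e_j,e_{j+1}),\qquad\mu,\mu'\ge0.
\]
The second block gives $\mu=\mu'$, and the third then shows that $\mu$ is constant.
So these values are exactly the nonnegative multiples of $(\lab(z),u,u)$. By
Lemma~\ref{lem:flow}(c), the new game has the same enforceable vectors as the game
$\GG$ with labels $\frac13(\lab(z),u,u)$. These are the vectors $\frac13(p,u,u)$
with $p$ enforceable in~$\GG$.
\end{proof}

\section{Achievable Sets for Reachability Objectives}\label{sec:sets}

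We first prove the necessary conditions. We then simulate counter machines that
carry a real vector, and use them to show that the conditions are sufficient.

\subsection{Necessary conditions}

\begin{lemma}\label{lem:upper}
For reachability objectives, $\Ach$ is convex, and the relation ``$\sigma$
achieves~$p$'' is arithmetical. Hence $\Ach$ is $\Sigma^1_1$. In a stopping game,
$\Ach$ is effectively closed. These descriptions are computable from the game.
\end{lemma}

\begin{proof}
{\em Convexity.}
For strategies $\sigma_1,\sigma_2$ and $\theta\in[0,1]$, let
$w=\theta w_{\sigma_1}+(1-\theta)w_{\sigma_2}$. The strategy defined by
$\sigma(\rho)(s')=w(\rho s')/w(\rho)$, where $w(\rho)>0$, has weight~$w$. Hence
$\mathbb P_s^{\sigma,\pi}=\theta\,\mathbb P_s^{\sigma_1,\pi}
+(1-\theta)\,\mathbb P_s^{\sigma_2,\pi}$ for all~$\pi$.

\step{Finite horizons.}
Let $\val_j^\ell(\sigma)$ be the minimum over $\pi$ of the probability of visiting
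the $j$-th target $T_j$ within $\ell$ moves. It is a minimum of finitely many
explicit rational polynomials in the probabilities used by~$\sigma$. Let
$\val_j(\sigma)=\sup_\ell\val_j^\ell(\sigma)$. Every $\pi$ gives $\Reach(T_j)$
probability at least $\val_j(\sigma)$. Conversely, consider the pure strategies
under which $T_j$ is visited within $\ell$ moves with probability at most
$\val_j(\sigma)$. They form a decreasing sequence of nonempty compact sets, so one
strategy lies in all of them. Thus $\sigma$ achieves $p$ if and only if
\[
\forall j\ \forall i\ \exists\ell:\ \val_j^\ell(\sigma)>p_j-2^{-i}.
\]

\step{Stopping games.}
Start from the set of sinks. Repeatedly add the probabilistic states with some
successor in the set, and the other states with all successors in the set. Every
state is eventually added, since otherwise the players could avoid the sinks
forever. So from every state, under all strategies, a sink is reached within $|S|$
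moves with probability at least $\eta=\delta_{\min}^{|S|}$. Here $\delta_{\min}$ is
the least transition probability, or $1$ if there is none. It follows that $\sigma$
achieves $p$ if and only if
\[
\val_j^{i|S|}(\sigma)\ge p_j-(1-\eta)^i\qquad\text{for all $j$ and all $i\ge1$.}
\]
Let $A_\ell$ be the set of $p\in[0,1]^k$ for which some $\sigma$ satisfies these
inequalities for $i\le\ell$. The space of strategies is compact, so $A_\ell$ is
compact and $\Ach=\bigcap_\ell A_\ell$. Whether a box misses $A_\ell$ is a sentence
of the theory of the reals. Hence the complement of $\Ach$ is the union of a
computable sequence of boxes.
\end{proof}

\subsection{Counter machines with real data}\label{sec:machines}

A \emph{machine} has finitely many control states, counters
$\nu_1,\dots,\nu_r\in\nat$, and data $x\in[0,1]^d$, where $d=0$ is allowed. An
extra counter $\nu_0$ increases by one at every decrement and is never read. A
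\emph{configuration} is a triple $(q,\nu,x)$. Each control state $q$ has one of the
following instructions, which defines the successor configurations:
\begin{itemize}
\item $\ins{inc}(i,q')$: increment $\nu_i$ and go to $q'$;
\item $\ins{test}(i,q',q'')$: go to $q'$ if $\nu_i=0$, and otherwise decrement
$\nu_i$ and go to $q''$;
\item $\ins{div}(j,\theta,q')$ with $\theta\in\{2,3\}$: divide $x_j$ by $\theta$
and go to $q'$;
\item $\ins{tick}(q')$: go to $q'$;
\item $\ins{fork}(q',q'')$ with $q'\neq q''$: go to both $q'$ and $q''$;
\item $\ins{guess}(q')$: add an arbitrary natural number to $\nu_1$ and go to $q'$;
\item $\ins{assert}(Ax\le\beta)$, for a fixed rational linear system: halt. The
configuration \emph{fails} if $x$ violates the system.
\end{itemize}
To \emph{reject} is to assert $0\le-1$. A set of configurations is \emph{safe} if
it contains no failing configuration, contains some successor of each of its
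$\ins{guess}$ configurations, and contains all successors of its other
configurations. With $\ins{inc}$ and $\ins{test}$ a machine can carry out any
algorithm on its counters~\cite{Min67}.

\step{Encoding.}
Let $g_1,\dots,g_r$ be distinct odd primes, let $g_0=2g_1\cdots g_r$, and let
$J=\{0,\dots,r\}$. The numbers $g_i$ are multiplicatively independent. We use $d+3$
registers $(h,a,b,x)$, and put
\[
t(\nu)=\prod_{i\in J}g_i^{-\nu_i},\qquad
\gamma(t)=(1,t,t^2),\qquad
\enc(\nu,x)=\bigl(\gamma(t(\nu)),x\bigr).
\]
An increment multiplies $t(\nu)$ by $1/g_i$, and a decrement multiplies it by
$g_i/g_0$. The purpose of $\nu_0$ is to make both factors smaller than~$1$.

\step{Rigidity.}
The linear form $b-2ta+t^2h$ takes the value $(t'-t)^2$ at $\gamma(t')$. Therefore
\begin{equation}\label{eq:rigid}
\mu\,\gamma(t)=\sum_i\mu_i\,\gamma(t_i)\ \text{ with all }\mu_i>0
\quad\Longrightarrow\quad t_i=t\ \text{ for all }i.
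\end{equation}

\step{Checking codes.}
For $I\subseteq J$, let $M_I$ be the set of numbers
$\prod_{i\in I}g_i^{-\nu_i}$ with $\nu_i\in\nat$. Let $\Gamma_I$ be the convex cone
generated by $\gamma(M_I\cup\{0\})$. It is closed, because this generating set is
compact and lies in the plane $h=1$. Let $\ins{up}_i$ be the halving instruction
that scales by $\frac1{2g_i^2}(1,g_i,g_i^2,1,\dots,1)$. We write programs as nested
expressions, with a fresh location for each subexpression. Define the location
\[
\Code_I=\ins{all}\Bigl(\ins{accept}(a,b,x_1,\dots,x_d\le h),\
\ins{split}\bigl(\ins{accept}(h=a=b),\ (\ins{up}_i;\Code_I)_{i\in I}\bigr)\Bigr).
\]

\begin{lemma}\label{lem:code}
If there is a run from $(\Code_I,(h,a,b,x))$, then $(h,a,b)\in\Gamma_I$ and
$x_j\le h$ for all~$j$. If $t\in M_I$ and $x\in[0,1]^d$, there is a run from
$(\Code_I,(\gamma(t),x))$ with finitely many nonzero labels, in which each split
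passes its whole label to one child.
\end{lemma}

\begin{proof}
Let $V$ be the set of triples $(h,a,b)$ that occur at the root of a run from
$\Code_I$. It is closed under positive multiples. The first $\ins{accept}$ gives
$a,b\le h$ on $V$, as well as $x_j\le h$. Put
$D_\theta=\mathrm{diag}(1,\theta,\theta^2)$, so that
$D_\theta\gamma(t)=\gamma(\theta t)$. The split shows that each $v=(h,a,b)\in V$
has the form $\mu\gamma(1)+\sum_{i\in I}D_{1/g_i}v^{(i)}$, with $\mu\ge0$ and
$v^{(i)}\in V$.

Iterating $\ell$ times gives $v=v'+(h',a',b')$. Here $v'\in\Gamma_I$, and
$(h',a',b')$ is a finite sum of vectors $D_\theta v''$ with $v''\in V$ and
$\theta\le2^{-\ell}$. Hence $a',b'\le2^{-\ell}h$. So $v$ is within $2^{-\ell}h$, in
each coordinate, of the point $v'+h'\gamma(0)\in\Gamma_I$. As $\Gamma_I$ is closed,
$v\in\Gamma_I$.

For the second claim, pass the whole label to some $\ins{up}_i$ such that
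$g_it\in M_I$, and repeat until $t=1$. Then pass it to $\ins{accept}(h=a=b)$.
\end{proof}

\step{Translation.}
For a rational $\theta\in(0,1]$, let $\ins{mul}(\theta)$ scale by
$(1,\theta,\theta^2,1,\dots,1)$. The program of a machine has a location for each
control state $q$, defined as follows.
\[
\begin{array}{l|l}
\text{instruction of }q&\text{location }q\\\hline
\ins{inc}(i,q')&\ins{mul}(1/g_i);q'\\
\ins{test}(i,q',q'')&\ins{split}\bigl(\ins{all}(\Code_{J\setminus\{i\}},q'),\ \
\ins{mul}(g_i/g_0);\ins{all}(\Code_J,q'')\bigr)\\
\ins{div}(j,\theta,q')&\text{scale the register $x_j$ by }1/\theta;\ q'\\
\ins{tick}(q')&\ins{scale}(\frac12,\dots,\frac12);q'\\
\ins{fork}(q',q'')&\ins{all}(q',q'')\\
\ins{guess}(q')&\ins{all}\bigl(\Code_J,\ \ins{split}(\ins{all}(\Code_J,q'),\ \
\ins{mul}(1/g_1);q)\bigr)\\
\ins{assert}(Ax\le\beta)&\ins{accept}(Ax\le h\beta)
\end{array}
\]
A configuration $(q,\nu,x)$ is \emph{winning} if there is a vanishing run from
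$(q,\enc(\nu,x))$.

\begin{lemma}\label{lem:sound}
Let $(q,\nu,x)$ be a configuration.
\begin{enumerate}
\item[(a)] Suppose $q$ is not a $\ins{guess}$, and consider any run from
$(q,\enc(\nu,x))$. Then the configuration does not fail. For each successor
$(q',\nu',x')$, the corresponding exit $q'$ in the translation of $q$ has label
$\enc(\nu',x')$, or half of it if $q$ is a $\ins{tick}$. In particular, if the
configuration is winning, so are its successors.
\item[(b)] Suppose $q$ is $\ins{guess}(q')$ and the configuration is winning. Then
$x=\sum_{j\in\nat}\mu_jx^{(j)}$ for a probability distribution $\mu$ on $\nat$,
where $(q',\nu+je_1,x^{(j)})$ is winning whenever $\mu_j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=t(\nu)$.

\step{Tests.}
Part (a) is immediate for all instructions except $\ins{test}$. There the label is
split as $y'+y''$. By Lemma~\ref{lem:code}, the first three registers of $y'$ are a
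nonnegative combination of points $\gamma(t')$ with
$t'\in M_{J\setminus\{i\}}\cup\{0\}$. Those of $y''$ are such a combination with
$t'\in(g_0/g_i)M_J\cup\{0\}$. By~\eqref{eq:rigid}, only $t'=t$ can have a positive
coefficient. By multiplicative independence, $t$ is in the first set exactly when
$\nu_i=0$, and in the second exactly when $\nu_i\ge1$. So the part sent to the wrong
branch has $h=a=b=0$. Its data registers are zero too, by Lemma~\ref{lem:code}.
Hence the correct branch receives the whole label.

\step{Guesses.}
Take a vanishing run. Let $y_j$ be the label at $q$ after $j$ turns of the loop, and
let $y'_j$ be the part of it that the split sends towards~$q'$. As above,
Lemma~\ref{lem:code} shows that in both parts of each split the first three
registers are nonnegative combinations of points $\gamma(t')$. By~\eqref{eq:rigid}
and induction on $j$, these registers of $y_j$ and of $y'_j$ are multiples of
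$\gamma(tg_1^{-j})$. The data registers of $y'_j$ are bounded by its register~$h$.
Hence $y'_j=\mu_j\enc(\nu+je_1,x^{(j)})$ with $\mu_j\ge0$ and $x^{(j)}\in[0,1]^d$.
If $\mu_j>0$, the subtree at $q'$ shows that this configuration is winning.

One resolution contains all the labels $y_j$, so $|y_j|\to0$. The loop scales
neither $h$ nor $x$. Therefore $\sum_j\mu_j=1$ and $\sum_j\mu_jx^{(j)}=x$.
\end{proof}

\step{Honest runs.}
For a configuration $(q,\nu,x)$ in a safe set, we define an \emph{honest run} from
$(q,\enc(\nu,x))$. At a test, pass the whole label to the correct branch. At a
guess, choose a successor $(q',\nu+je_1,x)$ in the safe set, pass the whole label
around the loop $j$ times, and then pass it to the exit. At $\Code$ locations, use
the runs of Lemma~\ref{lem:code}. All other children of splits get the zero run.
All $\ins{accept}$ conditions hold, because a safe set has no failing
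configuration.

\begin{lemma}\label{lem:complete}
Every infinite path with nonzero labels in an honest run follows an infinite
computation of the machine. If every cycle of the machine contains a $\ins{tick}$,
then every configuration in a safe set is winning.
\end{lemma}

\begin{proof}
Such a path never enters a $\Code$ location, since only finitely many labels below
it are nonzero. It also leaves each guess loop. This proves the first claim. In a
resolution of an honest run, the nonzero labels lie on a single path. If this path
is infinite, it meets infinitely many ticks. Labels never increase and are halved at
each tick, so the run is vanishing.
\end{proof}

From now on, except in Section~\ref{sec:mp}, we insert a $\ins{tick}$ before every
instruction of our machines. The program of a machine without $\ins{guess}$ is then
contracting.

\subsection{Achievable sets in general games}\label{sec:general}

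\step{Key ideas.}
Player~$\ma$ guesses the witness $f$ of~\eqref{eq:analytic} one entry at a time,
together with shrinking polytopes that contain the data. Player~$\mi$ may check at
each stage that the data lies in the current polytope. We begin with the half-spaces
that a machine can test. Let $\Lambda=\{\pm2^{-i}3^{-j}\mid i,j\in\nat\}$.

\begin{lemma}\label{lem:sep}
Let $F\subseteq\Delta_d$ be compact and convex, and let $x'\in\Delta_d\setminus F$.
There is $\alpha\in\Lambda^d$ with $\alpha\cdot x'<0$ and $\alpha\cdot x>0$ for all
$x\in F$.
\end{lemma}

\begin{proof}
Every affine function on $\Delta_d$ is linear. So by strict separation, the real
vectors $\alpha$ with these properties form a nonempty open cone. Since
$\log2/\log3$ is irrational, the numbers $\pm2^i3^j$ with $i,j\in\mathbb Z$ are dense
in~$\real$. Take a vector of the cone with such entries, and divide it by a large
power of~$6$.
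\end{proof}

\step{Testing a polytope.}
For a finite set $L\subseteq\Lambda^d$, let
$P(L)=\{x\in\Delta_d\mid\alpha\cdot x\ge0\text{ for all }\alpha\in L\}$. A machine
that has $L$ coded in its counters can execute the following routine,
$\ins{require}(L)$. It forks off a branch that asserts $x\in\Delta_d$. For each
$\alpha\in L$, it forks off a branch that uses $\ins{div}$ to replace every $x_j$ by
$|\alpha_j|x_j$, and then asserts $\sum_j\mathrm{sign}(\alpha_j)x_j\ge0$. The main
branch continues with $x$ unchanged. Only finitely many different $\ins{assert}$
instructions are needed. All side branches halt, and none of them fails if and only
if $x\in P(L)$.

For $x\in\Delta_d$, put
$\varphi(x)=\frac18(1,1,1,x_1,\dots,x_d,4)\in\Delta_{d+4}$.

\begin{theorem}\label{thm:general}
For $K\subseteq\Delta_d$ the following are equivalent:
\begin{enumerate}
\item $K$ is convex and $\Sigma^1_1$;
\item $K$ is a section of the achievable set of a game with reachability objectives;
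\item $K$ is a section of the achievable set of a deterministic game with
reachability objectives;
\item there is a game whose targets are $d+4$ distinct sinks and in which
$\Ach\cap\Delta_{d+4}=\varphi(K)$.
\end{enumerate}
The games can be computed from a description~\eqref{eq:analytic} of a convex set~$K$.
\end{theorem}

In item~4 every achievable vector has sum at most~$1$. So $\varphi(K)$ is a face of
$\Ach$, and all its points are maximal in $\Ach$.

\begin{proof}
Items 3 and 4 each imply item~2, which implies item~1 by Lemma~\ref{lem:upper}.
Assume item~1, and let $K$ be given by~\eqref{eq:analytic}.

\step{The machine.}
The machine starts in a state $q_0$ with all counters zero, and works in rounds
$\ell=1,2,\dots$. In round $\ell$ it guesses a number that codes $f_\ell\in\nat$ and
a finite set $L_\ell\subseteq\Lambda^d$. Put $P_0=\Delta_d$ and $P_\ell=P(L_\ell)$.
The machine rejects unless
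\begin{enumerate}
\item[(A1)] $P_\ell$ is nonempty, is contained in $P_{\ell-1}$, and has diameter at
most $2^{-\ell}$; and
\item[(A2)] $P_\ell\not\subseteq B_i$ for each $i\le\ell$ such that $v_i$ is a prefix
of $f_1\dots f_\ell$.
\end{enumerate}
These conditions on rational polytopes are decidable. The machine then executes
$\ins{require}(L_\ell)$ and starts the next round. We claim that for $x\in\Delta_d$,
\begin{equation}\label{eq:claim}
(q_0,0,x)\text{ is winning}\iff x\in K.
\end{equation}

\step{Points of $K$ are winning.}
Let $x\in K$, with witness $f$ in~\eqref{eq:analytic}. For each $\ell$, apply
Lemma~\ref{lem:sep} to $F=\{x\}$ and to each point of $\Delta_d$ at distance at least
$2^{-\ell-1}$ from~$x$. By compactness, finitely many of the resulting half-spaces
exclude all these points. Let $L_\ell$ consist of their vectors $\alpha$ together
with those of the earlier rounds. Then $x\in P_\ell$ and (A1) holds. Condition (A2)
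holds because $x\notin B_i$ whenever $v_i$ is a prefix of~$f$. So the configurations
reached with these guesses form a safe set, and Lemma~\ref{lem:complete} applies.

\step{Winning points are in $K$.}
Consider a winning configuration at the start of round~$\ell$. By
Lemma~\ref{lem:sound}, its data is a countable convex combination of the data of
winning configurations just after the guess. Apply Lemma~\ref{lem:sound}(a) to each
of these along the rest of the round, including the side branches. It follows that
the guess satisfies (A1) and (A2), that the data lies in $P_\ell$, and that the
configuration at the start of round $\ell+1$ is winning.

Start from a winning configuration $(q_0,0,x)$, and in each round draw the guess at
random according to such a convex combination. This defines a random sequence
$(f_\ell,P_\ell,X_\ell)_{\ell\ge1}$, where $X_\ell\in P_\ell$ is the data after round
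$\ell$ and $\mathbb EX_\ell=x$. By (A1), the polytopes $P_\ell$ shrink to one point
$X$, and $X_\ell\to X$. Suppose that $v_i$ is a prefix of $f=f_1f_2\dots$ and
$X\in B_i$. As $B_i$ is open, $P_\ell\subseteq B_i$ for all large $\ell$, contrary
to~(A2). So $f$ witnesses that $X\in K$. By bounded convergence $\mathbb EX=x$, and
Lemma~\ref{lem:bary} gives $x\in K$. This proves~\eqref{eq:claim}.

\step{The game.}
Add to the program of the machine the initial location
$\ins{all}(\ins{accept}(h=a=b=|x|),q_0)$, and apply Lemma~\ref{lem:compile}. By
Lemma~\ref{lem:flow}(c), the enforceable vectors are the vectors $(y,|y|)$ with
$|y|=\frac12$ such that $y$ has a vanishing run from the initial location. The new
$\ins{accept}$ says that $y=\frac18(1,1,1,x)=\frac18\enc(0,x)$ for some
$x\in\Delta_d$. By~\eqref{eq:claim}, the set of enforceable vectors is therefore
$\varphi(K)$. Now Lemma~\ref{lem:targets}(a) gives item~4, and
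Lemma~\ref{lem:targets}(b) gives item~3.
\end{proof}

\subsection{Achievable sets in stopping games}

\begin{theorem}\label{thm:stopping}
For $K\subseteq\Delta_d$ the following are equivalent:
\begin{enumerate}
\item $K$ is convex and effectively closed;
\item $K$ is a section of the achievable set of a stopping game with reachability
objectives;
\item there is a stopping game whose targets are $d+4$ distinct sinks and in which
$\Ach\cap\Delta_{d+4}=\varphi(K)$.
\end{enumerate}
The game can be computed from an enumeration of the complement of a convex set $K$ by
boxes.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:upper} it suffices to derive item~3 from item~1. Let $H$ be the set
of $\alpha\in\Lambda^d$ with $\alpha\cdot x>0$ for all $x\in K$. By compactness,
$\alpha\in H$ if and only if finitely many of the boxes that form the complement of
$K$ cover the polytope $\{x\in\Delta_d\mid\alpha\cdot x\le0\}$. So $H$ is computably
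enumerable. By Lemma~\ref{lem:sep},
\[
K=\{x\in\Delta_d\mid\alpha\cdot x\ge0\text{ for all }\alpha\in H\}.
\]
Let the machine enumerate $H$ and execute $\ins{require}(\{\alpha\})$ for each
element. It has no $\ins{guess}$. By Lemmas~\ref{lem:sound}(a)
and~\ref{lem:complete}, a configuration is winning exactly when no failing
configuration is reachable from it. So \eqref{eq:claim} holds. The program is
contracting, and we finish as in Theorem~\ref{thm:general}, using the stopping game of
Lemma~\ref{lem:compile}.
\end{proof}

\subsection{Shapes and values}

The two theorems answer the geometric questions recorded in~\cite{ACKWW20}.

\begin{corollary}\label{cor:shapes}
There is a stopping game with seven targets whose achievable set has a disc as a face.
There is a game with six targets whose achievable set is not closed, and a game with
seven targets whose achievable set is not Borel.
\end{corollary}

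\begin{proof}
For the first two claims, let $K$ be a closed disc in $\Delta_3$ with rational center
and radius, and the segment $\Delta_2$ without its endpoints. For the third, let
$A\subseteq[0,1]$ be $\Sigma^1_1$ and not Borel. Put
$\chi(t)=(t^2,2t(1-t),(1-t)^2)\in\Delta_3$, and let $K$ be the convex hull of
$\chi(A)$. By Carath\'eodory's theorem $K$ is $\Sigma^1_1$. Since $\chi(t)$ is an
invertible linear image of $\gamma(t)$, \eqref{eq:rigid} shows that $\chi(t)\in K$ if
and only if $t\in A$. So $A$ is the preimage of $\Ach$ under the continuous map
$t\mapsto\varphi(\chi(t))$.
\end{proof}

Consider targets $T_0,T_1,\dots,T_k$ and a rational vector $p$ that is achievable for
$T_1,\dots,T_k$. The \emph{constrained value} is $\sup\{p_0\mid(p_0,p)\in\Ach\}$.

\begin{corollary}\label{cor:values}
The constrained values of stopping games are exactly the upper semicomputable numbers
in $[0,1]$, and $k=6$ suffices to obtain all of them. No algorithm computes constrained
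values with error less than~$\frac14$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:upper}, the rationals above a constrained value can be enumerated.
Conversely, let $\xi\in[0,1]$ be upper semicomputable. Apply
Theorem~\ref{thm:stopping} to $K=\{(1-\theta,\theta)\mid0\le\theta\le\xi\}$, and let
$s_K$ be the initial state of the resulting game. Add a new initial state that moves
with probability $\frac12$ to $s_K$, and otherwise to a new $\ma$ state. There $\ma$
chooses between probabilistic states $s_1$ and $s_2$, which lead to the six sinks with
distributions $\varphi(1,0)$ and $\varphi(0,1)$.

Let $p=\varphi(\frac12,\frac12)$. If $\ma$ chooses $s_1$ with probability $\theta$,
then achieving $p$ amounts to achieving $\varphi(1-\theta,\theta)$ from~$s_K$. This is
possible if and only if $\theta\le\xi$. So the constrained value is $\xi/2$ for
$T_0=\{s_1\}$, and $(1+\xi)/2$ for $T_0=\{s_1,s_K\}$. These forms cover all upper
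semicomputable numbers in $[0,1]$. For the last claim, let $\xi$ be $0$ if a given
Turing machine halts and $1$ otherwise. The game is computable from the Turing machine,
and its constrained value for $T_0=\{s_1\}$ is $0$ or $\frac12$ accordingly.
\end{proof}

This does not conflict with the approximation algorithm of~\cite{ACKWW20}, which allows
an error in every coordinate. Here the constraints must hold exactly.

\section{Complexity of the Achievability Problem}\label{sec:complexity}

In this section machines have no data ($d=0$), so the games have dimension four. A
machine receives an input $e\in\nat$ in counter $\nu_2$, with the other counters zero.
The corresponding threshold vector is
\[
p^{(e)}=\frac{(1,\ t,\ t^2,\ 1+t+t^2)}{2(1+t+t^2)},\qquad t=g_2^{-e}.
\]
By Lemmas~\ref{lem:flow}, \ref{lem:compile} and~\ref{lem:targets}(a), each machine
yields a game with four targets in which $p^{(e)}$ is achievable if and only if the
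initial configuration with input $e$ is winning.

\subsection{Reachability objectives}

\begin{theorem}\label{thm:complexity}
The achievability problem for reachability objectives is
\begin{enumerate}
\item $\Sigma^1_1$-complete in general;
\item $\Pi^0_1$-complete in stopping games;
\item $\Sigma^0_1$-complete if player~$\ma$ is restricted to finite-memory strategies.
\end{enumerate}
Each lower bound holds in a fixed game with four targets, where the input is only the
threshold vector. The first also holds in a fixed deterministic game, with more
targets.
\end{theorem}

\begin{proof}
{\em Upper bounds.}
The first two follow from Lemma~\ref{lem:upper}. For the third, fix a memory automaton
and treat the probabilities of the strategy as real unknowns. Player~$\mi$ then faces a
finite MDP. Its minimal reachability probabilities are the least nonnegative solution
of the Bellman equations. So the existence of suitable probabilities is a sentence of
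the theory of the reals. It remains to enumerate the automata.

\step{General games.}
Let the machine guess numbers $f_1,f_2,\dots$ and reject as soon as
$f_1\dots f_\ell\notin\mathcal T_e$. An infinite branch of $\mathcal T_e$ gives a safe
set, so the initial configuration is winning by Lemma~\ref{lem:complete}. Conversely,
from a winning initial configuration, Lemma~\ref{lem:sound} yields an infinite
computation through winning configurations. Its guesses form an infinite branch.
Lemma~\ref{lem:targets}(b) gives the deterministic game.

\step{Stopping games.}
Let the machine simulate the $e$-th Turing machine and reject if it halts. The program
is contracting, and the initial configuration is winning if and only if the Turing
machine runs forever.

\step{Finite memory.}
Let the machine guess a number $N$ and simulate the $e$-th Turing machine for $N$
steps. It halts without failing if the Turing machine has halted, and rejects
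otherwise. If the Turing machine runs forever, no strategy achieves $p^{(e)}$. If it
halts, some honest run has finitely many nonzero labels, and so the corresponding flow
has finitely many nonzero vectors. The strategy of Lemma~\ref{lem:flow}(a) is then
prescribed on finitely many histories only, and can be taken to have finite memory.
\end{proof}

\begin{corollary}
In some game with four targets, some rational vector is achievable, but is not achieved
by any hyperarithmetical strategy.
\end{corollary}

\begin{proof}
Take the game of Theorem~\ref{thm:complexity}(1). By Kleene's theorem on restricted
quantification~\cite{Mos09}, the class $\Pi^1_1$ is closed under existential
quantification over hyperarithmetical objects. So by Lemma~\ref{lem:upper}, the set of
$e$ such that a hyperarithmetical strategy achieves $p^{(e)}$ is~$\Pi^1_1$. It cannot
equal the $\Sigma^1_1$-complete set $\{e\mid p^{(e)}\in\Ach\}$.
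\end{proof}

\subsection{Mean-payoff objectives}\label{sec:mp}

Reaching a sink is a mean-payoff objective, with reward $0$ on that sink and $-1$
elsewhere. So the constructions above also apply to the problem of~\cite{CD16}. That
problem is harder still, because its objectives can distinguish among the plays that
are never absorbed.

\begin{theorem}\label{thm:meanpayoff}
The achievability problem for objectives $\MeanInf_1,\dots,\MeanInf_k$ is
$\Sigma^1_1$-hard for $k=4$ and $\Pi^1_1$-hard for $k=5$, each in a fixed game. In
particular, it has no many-one reduction to the achievability problem for reachability
objectives.
\end{theorem}

\begin{proof}
In view of Theorem~\ref{thm:complexity}, only $\Pi^1_1$-hardness remains.

\step{The machine.}
We use neither $\ins{guess}$ nor $\ins{tick}$. A loop made of $\ins{fork}$ and
$\ins{inc}$ lets player~$\mi$ either choose a natural number or stay in the loop
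forever. In round $\ell$, player~$\mi$ chooses $f_\ell$. If
$f_1\dots f_\ell\notin\mathcal T_e$, the machine halts without failing. Otherwise $\mi$
chooses a number $N_\ell$ in a separate counter. A single $\ins{test}$ instruction
$q_*$, which loops to itself, counts this number down, and the next round begins. No
configuration fails, so the set of all configurations is safe.

\step{The objectives.}
Build the game $\GG_\PP$ of this machine and apply Lemma~\ref{lem:targets}(a). For
$j\le4$, let $\rwd_j$ be $-1$ on $\top_j$ and $0$ elsewhere, and give $\MeanInf_j$ the
threshold $1-p^{(e)}_j$. These four constraints say that
$\out(\sigma,\pi)\le p^{(e)}$ for all~$\pi$. Let $\rwd_5$ be $-1$ on $[q_*]$ and $0$
elsewhere, and give $\MeanInf_5$ the threshold~$1$. We show that the five thresholds
are achievable if and only if $\mathcal T_e$ has no infinite branch.

\step{No infinite branch.}
An honest run gives a flow of value $p^{(e)}$, and Lemma~\ref{lem:flow}(a) gives a
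strategy that meets the first four thresholds. Almost surely all prefixes of the play
have positive weight. By Lemma~\ref{lem:complete}, such a play reaches a sink or
follows an infinite computation. Since $\mathcal T_e$ has no infinite branch, an
infinite computation eventually stays in one of the loops of player~$\mi$. In both
cases $[q_*]$ is visited finitely often, so $\MeanInf_5$ holds.

\step{An infinite branch.}
Consider the computation in which $\mi$ chooses the entries of an infinite branch, and
the play that follows it through the gadgets. For some constant $\kappa$, choosing
$N_\ell\ge1$ and counting it down takes at most $\kappa N_\ell$ moves, and visits
$[q_*]$ at least $N_\ell$ times. Let each $N_\ell$ exceed the length of the history
that precedes its choice. Then the average of $\rwd_5$ is at most $-1/(\kappa+1)$ after
each round, so this play violates $\MeanInf_5$.

Now let $\sigma$ meet the first four thresholds. By Lemma~\ref{lem:flow}(b),
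$w_\sigma=|m|$ for a flow $m$ of value $p^{(e)}$, and by Lemma~\ref{lem:compile}(a)
this flow gives a run. There are no ticks. So by Lemma~\ref{lem:sound}(a), the register
$h$ keeps its initial value $p^{(e)}_1>0$ along the computation. Hence every prefix of
the play has weight at least $p^{(e)}_1$. Against a pure strategy of $\mi$ that follows
it, this single play has positive probability. So $\sigma$ misses the fifth threshold.
\end{proof}

\section{Conclusion}\label{sec:con}

We have characterized the rational sections of achievable sets for reachability
objectives. They are the convex $\Sigma^1_1$ sets in general games and in deterministic
games, and the convex effectively closed sets in stopping games. The construction gives
the exact degree of the achievability problem for reachability objectives, and shows
that the problem with one threshold for each mean-payoff objective is strictly harder
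under many-one reductions.

Three questions remain. We do not claim that four auxiliary targets, or four targets
for $\Sigma^1_1$-hardness, are the least possible. Our theorems describe sections, and
do not say which convex sets are the whole achievable set of a game. Finally, for
mean-payoff objectives we have proved only lower bounds, and the exact degree of that
problem is not determined here.

\end{document}
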